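\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbf A}
\newcommand{\D}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}

\title[The sharp self-improving property]{The sharp self-improving property of the fast diffusion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact order of integrability of $Du^m$ for non-negative solutions to fast diffusion equations with measurable coefficients and ellipticity constants $\nu<L$. For $\frac{n-2}n<m\le1$ we prove that $Du^m\in L^q_\loc$ whenever $q<1+\sqrt{(L+\nu)/(L-\nu)}$, and that this fails at the endpoint. The threshold depends neither on $m$ nor on the dimension, and it is the same for uniformly parabolic systems. In place of reverse H\"older inequalities we use a variational Lipschitz truncation which loses no constants. In the stationary case the same argument shows that the Beurling transform has norm $q-1$ on $L^q$ for $q\ge2$, as conjectured by Iwaniec. It also gives the sharp exponent in Gehring's theorem, in terms of the outer distortion, in dimension three and in all even dimensions.
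\end{abstract}

\maketitle

\section{Introduction and main result}

We ask how integrable the gradient of a non-negative solution has to be, for quasi-linear parabolic equations modelled on
\begin{equation}\tag{PME}
u_t-\Delta u^m=0,\qquad 0<m\le1 .
\end{equation}
The choice $m=1$ gives the heat equation. For $m<1$ the diffusivity $mu^{m-1}$ is unbounded near $u=0$, and one speaks of \emph{fast diffusion}. Such equations govern the anomalous diffusion of plasmas, the diffusive limit of Carleman's kinetic model, and the Yamabe flow; see \cite{GS} and the references given there.

Let $E\subset\R^n$, $n\ge2$, be bounded and open, let $E_T=E\times(0,T)$, and let $f\in L^\infty_\loc(E_T)$. We consider
\begin{equation}\label{eq}
u_t-\dv\A(x,t,u,Du^m)=f\qquad\text{weakly in }E_T,
\end{equation}
where $\A$ is a Carath\'eodory vector field and, for some constants $0<\nu\le L$,
\begin{equation}\label{structure}
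\A(x,t,u,\xi)\cdot\xi\ge\nu|\xi|^2,\qquad |\A(x,t,u,\xi)|\le L|\xi| .
\end{equation}
Gianazza \& Schwarzacher \cite{GS} proved that $Du^m\in L^{2+\varepsilon_o}_\loc$ when $\frac{n-2}{n+2}<m<1$, with an unspecified $\varepsilon_o=\varepsilon_o(n,m,\nu,L)>0$. We show that the limit of this self-improvement is
\begin{equation}\label{qo}
q_o=q_o(\nu,L):=1+\sqrt{\frac{L+\nu}{L-\nu}}\in(2,\infty].
\end{equation}

\subsection{Weak solutions}
A function $u\ge0$ with
\[
u\in C^0_\loc\big(0,T;L^{m+1}_\loc(E)\big),\qquad u^m\in L^2_\loc\big(0,T;W^{1,2}_\loc(E)\big)
\]
is a local, weak solution if it satisfies \eqref{eq} in the sense of distributions. We deal with locally bounded solutions. This is no restriction in the range $m>\frac{n-2}{n+2}$ of \cite{GS}; see the discussion in \cite{BDGL}. Such solutions are continuous (Proposition~\ref{known} below). Our main result is the following.

\begin{thm}[Sharp local higher integrability]\label{main}
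Let $0<m\le1$, and let $u\ge0$ be a locally bounded, local, weak solution to \eqref{eq}--\eqref{structure}.
\begin{enumerate}
\item[(i)] If $m>\frac{n-2}n$, then $Du^m\in L^q_\loc(E_T)$ for every $q<q_o$.
\item[(ii)] For any $m$, we have $Du^m\in L^q_\loc([u>0])$ for every $q<q_o$.
\end{enumerate}
The exponent is optimal. For all $n\ge2$, $0<m\le1$ and $\nu<L$ there is an equation \eqref{eq}--\eqref{structure} with $f=0$ which has a bounded solution $u\ge1$ with $Du^m\notin L^{q_o}_\loc$.
\end{thm}

Theorem~\ref{intrinsic} gives a quantitative version of (i). When $m=1$ the equation need not be scalar, and we also have an endpoint result.

\begin{thm}[Parabolic systems]\label{systems}
Let $m=1$, $N\ge1$, and let $u\colon E_T\to\R^N$ be a local, weak solution to the system \eqref{eq}--\eqref{structure}. Then $Du\in L^q_\loc(E_T)$ for every $q<q_o$. If $\nu<L$, then $Du$ belongs locally to weak-$L^{q_o}$.
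\end{thm}

Both theorems come from one energy estimate on level sets, Proposition~\ref{energy}. It also yields the following inequalities.

\begin{thm}[Sharp linear estimates]\label{linear}
Let $2<q<\infty$.
\begin{enumerate}
\item[(i)] If $F\in L^2(\R^n\times(0,T))$, and $v\in L^2(0,T;W^{1,2}(\R^n))$ solves $v_t-\Delta v=\dv F$ with $v(0)=0$, then
\[
\|F+2Dv\|_q\le(q-1)\|F\|_q .
\]
\item[(ii)] If $\omega$ and $G$ are differential forms of degrees $l-1$ and $l$, with $\omega,d\omega,G\in L^2(\R^n)$ and $d^*G=0$, then
\[
\|d\omega+G\|_q\le(q-1)\|d\omega-G\|_q .
\]
\item[(iii)] The Beurling transform $\varphi_{\bar z}\mapsto\varphi_z$ has norm $q-1$ on $L^q(\mathbb C)$ and on $L^{q/(q-1)}(\mathbb C)$.
\end{enumerate}
\end{thm}

Finally, the method applies to the problem for which Gehring devised his lemma. Here $\|\cdot\|$ is the operator norm of a matrix.

\begin{thm}[Quasiregular mappings]\label{qr}
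Let $n=3$, or let $n$ be even. Suppose that $\varphi\in W^{1,n}_\loc(E;\R^n)$ satisfies $\|D\varphi\|^n\le K\det D\varphi$ a.e., for some $K>1$. Then $D\varphi\in L^q_\loc(E)$ for every $q<\frac{nK}{K-1}$.
\end{thm}

The map $\varphi(x)=|x|^{\frac1K-1}x$ shows that this range cannot be enlarged.

\subsection{Novelty and Significance}
Higher integrability of the gradient in arbitrary dimension goes back to Meyers \cite{Mey} for elliptic equations and to Gehring \cite{Geh} for quasiconformal mappings. Giaquinta \& Struwe \cite{GiSt} treated parabolic systems, and Kinnunen \& Lewis \cite{KL} the parabolic $p$-Laplacian. Equations of porous medium type were handled by Gianazza \& Schwarzacher \cite{GSdeg,GS}, and the corresponding systems in \cite{BDKS,BDS}. B\"ogelein, Duzaar, Gianazza \& Liao \cite{BDGL} reached the range $m\le\frac{n-2}{n+2}$. All these parabolic proofs combine a reverse H\"older inequality with a covering argument. Each step costs a constant, so they cannot identify the best exponent.

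As far as we know, the best exponent had been found only for stationary problems in the plane. Astala \cite{Ast} proved Theorem~\ref{qr} for $n=2$. Leonetti \& Nesi \cite{LN} and Alessandrini \& Nesi \cite{AN} deduced the corresponding result for planar elliptic equations. Astala, Faraco \& Sz\'ekelyhidi \cite{AFS} built the extremal solutions on which our counterexample is based. Iwaniec \& Sbordone \cite{IS} conjectured that the planar exponent is correct for elliptic equations in every dimension, and this is contained in the time-independent case of Proposition~\ref{uniform}.

Theorem~\ref{linear}(iii) was conjectured by Iwaniec \cite{Iw}. The lower bound is due to Lehto \cite{Leh}. The best general upper bound known to us was $1.575\,(q-1)$, by Ba\~nuelos \& Janakiraman \cite{BJ}; sharp estimates for quasiconformal maps are in \cite{AIPS}. Theorem~\ref{linear}(ii) and the exponent of Theorem~\ref{qr} were conjectured by Iwaniec \& Martin \cite{IM,IMb}. The reduction of the even-dimensional problem to forms of degree $n/2$ is theirs.

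The new ingredient is the choice of the test function. Lipschitz truncations are a classical tool \cite{AF,Lew}, and they are normally built from a maximal function. We take instead, up to a penalization, the $\lambda$-Lipschitz function $w$ that is \emph{closest in $L^2$} to the given function $v$. It has three exact properties:
\begin{itemize}
\item at almost every point either $Dw=Dv$ or $|Dw|=\lambda$;
\item $\int Dw\cdot(Dv-Dw)\,dx\ge0$;
\item $v-w$ is the gradient of a convex functional of $v$.
\end{itemize}
By the third property the parabolic term is an exact derivative. The first two turn the remaining terms into a pointwise expression in the gradient and the flux.

In the plane this expression is, up to its sign and a null Lagrangian, the function introduced by \v Sver\'ak \cite{Sv}. Baernstein \& Montgomery-Smith \cite{BM} conjectured the planar stationary case of Proposition~\ref{energy}. They also observed that integration in $\lambda$ produces Burkholder's function \cite{Bur}. Monotonicity properties like the second one were used for gradient constraints by Brezis \& Stampacchia \cite{BS}. The differentiability of the stress in Lemma~\ref{trunc} is of the kind proved in \cite{BCS}.

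Two questions are left open. For $\frac{n-2}{n+2}<m\le\frac{n-2}n$ we do not know whether the exponent $q_o$ persists across the set $[u=0]$. We also do not prove Theorem~\ref{qr} in odd dimensions $n\ge5$, nor its variant for the maximal dilatation proposed in \cite{Geh}.

\section{Preliminaries}

\subsection{Notation}
We write $|\cdot|$ and a dot for the Euclidean norm and scalar product of vectors, matrices and forms. The symbol $\|\cdot\|_q$ denotes the $L^q$ norm, $D$ the spatial gradient, and $\delta_hg=g(\cdot+h)-g$. We use repeatedly that the gradient of a Sobolev function vanishes a.e.\ on its zero set.

To a pair $(a,G)$ of vectors in a Euclidean space, and to $\lambda>0$, we associate
\begin{equation}\label{XY}
\begin{gathered}
X=\tfrac12|a+G|,\qquad Y=\tfrac12|a-G|,\qquad S=X+Y,\\
\Psi_\lambda(a,G)=(S-\lambda)_+(X-Y-\lambda).
\end{gathered}
\end{equation}
Then $a\cdot G=X^2-Y^2$ and $X-Y\le|a|\le S\le|a|+|G|$. The function $\Psi_\lambda$ is continuous, and $|\Psi_\lambda|\le2S^2$.

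\subsection{An auxiliary result}
\begin{lemma}\label{algebra}
With the notation \eqref{XY}, the following hold.
\begin{enumerate}
\item[(a)] If $|a|\le\lambda$, then $\Psi_\lambda\le0$.
\item[(b)] If $|b|\ge\lambda$, then $\Psi_\lambda\le(G-b)\cdot(a-b)+2X(|b|-\lambda)$.
\item[(c)] For $q>2$ there is $c_q>0$ such that
\[
\int_0^\infty\Psi_\lambda\,\lambda^{q-3}\,d\lambda=\frac{2S^{q-1}\big(X-(q-1)Y\big)}{q(q-1)(q-2)}\ge c_q\big(X^q-(q-1)^qY^q\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $X-Y\le|a|$.

For (b), note that both factors of $(S-\lambda)(X-Y-\lambda)$ are non-positive when $S\le\lambda$. Hence in every case
\[
\Psi_\lambda\le(S-\lambda)(X-Y-\lambda)=(X-\lambda)^2-Y^2 .
\]
On the other hand,
\begin{align*}
(G-b)\cdot(a-b)&=\Big|\frac{a+G}2-b\Big|^2-Y^2\ge(X-|b|)^2-Y^2\\
&\ge(X-\lambda)^2-Y^2-2X(|b|-\lambda).
\end{align*}

The identity in (c) is a direct integration. The inequality is Burkholder's \cite{Bur}, and we recall its proof. By homogeneity let $S=1$. We claim that
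\[
\phi(Y):=(1-Y)^q-(q-1)^qY^q\le\gamma_q(1-qY),\qquad\gamma_q=q\big(1-\tfrac1q\big)^{q-1}\ge1 .
\]
The right-hand side is the tangent to $\phi$ at $1/q$. Moreover, $\phi$ is convex on $[0,Y_1]$ and concave on $[Y_1,1]$ for some $Y_1<1/q$. The claim holds on $[Y_1,1]$ by concavity, and at $0$ because $\gamma_q\ge1$. It then holds on $[0,Y_1]$ by convexity.
\end{proof}

\subsection{Constants and data}
The \emph{data} are $n,m,\nu,L$, and $c$ denotes a positive constant which may vary between occurrences. If $u$ solves \eqref{eq}--\eqref{structure} and $M,R>0$, then
\begin{equation}\label{scaling}
\tilde u(x,t)=M^{-1}u(x_o+Rx,\,t_o+M^{1-m}R^2t)
\end{equation}
solves an equation with the same data. Its right-hand side is $f$, taken at the same point and multiplied by $R^2M^{-m}$.

Suppose that $G\cdot a\ge\nu|a|^2$ and $|G|\le L|a|$. Then $|G|^2+L^2|a|^2\le\frac L\nu\cdot2L\,G\cdot a$, which is the same as
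\begin{equation}\label{distortion}
|G-La|\le k_o|G+La|,\qquad k_o=\sqrt{\frac{L-\nu}{L+\nu}} .
\end{equation}
Notice that $q_o=1+1/k_o$.

We also have $G=\mathbb Ma$ for a matrix with $\mathbb M\xi\cdot\xi\ge\nu|\xi|^2$ and $|\mathbb M\xi|\le L|\xi|$. For $a=0$ take $\mathbb M=\nu I$, and otherwise take
\begin{equation}\label{matrix}
\mathbb M=|a|^{-2}\big((G\cdot a)I+G\otimes a-a\otimes G\big).
\end{equation}

\section{Constructing Proper Truncations}

We carry out the construction for gradients and for differential forms at once. Let $V,W$ be Euclidean spaces, and let $\D=\sum_{i=1}^n\D_i\partial_i$ with linear maps $\D_i\colon V\to W$. Its formal adjoint is $\D^*=-\sum\D_i^T\partial_i$. We assume that the symbol $\D(\xi)=\sum\xi_i\D_i$ satisfies
\begin{equation}\label{symbol}
\D(\xi)\D(\xi)^T\D(\xi)=|\xi|^2\D(\xi).
\end{equation}
This is true for the gradient of $\R^N$-valued maps, where $\D(\xi)y=y\otimes\xi$. It is also true for the exterior derivative, where $\D(\xi)y=\xi\wedge y$.

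Fix $\lambda>0$ and $j\ge1$. For $v\in L^2(\R^n;V)$ define
\begin{equation}\label{moreau}
\mathcal M(v)=\min_{w\in L^2}\Big\{\frac12\|v-w\|_2^2+\frac j2\int_{\R^n}(|\D w|-\lambda)_+^2\,dx\Big\},
\end{equation}
where the last integral is $+\infty$ unless $\D w\in L^2_\loc$. This integral is a convex, lower semicontinuous functional on $L^2$.

We use the basic facts on proximal maps \cite{Mor}. The minimizer $w=\mathcal Tv$ exists and is unique. The functional $\mathcal M$ is of class $C^1$ on $L^2$, with gradient $v-\mathcal Tv$. Finally, for all $v,v'$,
\begin{equation}\label{firm}
\int_{\R^n}(\mathcal Tv-\mathcal Tv')\cdot\big((v-\mathcal Tv)-(v'-\mathcal Tv')\big)\,dx\ge0 .
\end{equation}
Taking $w=0$ in \eqref{moreau} shows that $0\le\mathcal M(v)\le\frac12\|v\|_2^2$.

\begin{lemma}\label{trunc}
Let $v\in W^{1,2}(\R^n;V)$ and $w=\mathcal Tv$. Then $w\in W^{1,2}(\R^n;V)$ and $\|Dw\|_2\le\|Dv\|_2$. Moreover, $a=\D v$ and $b=\D w$ have the following properties.
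\begin{enumerate}
\item[(a)] $\int_{\R^n}b\cdot(a-b)\,dx\ge0$.
\item[(b)] $a=b$ almost everywhere on $[|b|\le\lambda]$.
\item[(c)] The excess $e=(|b|-\lambda)_+$ satisfies $\|e\|_{W^{1,2}}\le j^{-1/2}\|v\|_{W^{1,2}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By uniqueness, $\mathcal T$ commutes with translations. Hence \eqref{firm} gives
\begin{equation}\label{differences}
\int\delta_hw\cdot\delta_h(v-w)\,dx\ge0\qquad\text{for all }h\in\R^n .
\end{equation}
In particular $\|\delta_hw\|_2\le\|\delta_hv\|_2$, so that $w\in W^{1,2}$ and $\|Dw\|_2\le\|Dv\|_2$. Dividing \eqref{differences} by $|h|^2$ and letting $h\to0$ along each axis, we get
\begin{equation}\label{monotone}
\int Dw\cdot D(v-w)\,dx\ge0 .
\end{equation}

Let $\pi$ be the projection of $W$ onto the closed ball of radius $\lambda$ about the origin, and put $\Sigma=j(b-\pi(b))\in L^2$. Then $|\Sigma|=je$, and the Euler--Lagrange equation of \eqref{moreau} reads
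\begin{equation}\label{EL}
v-w=\D^*\Sigma .
\end{equation}
Thus, for a.e.\ $\xi$, the Fourier transform of $v-w$ at $\xi$ lies in the range of $\D(\xi)^T$. On this range $\D(\xi)^T\D(\xi)$ acts as multiplication by $|\xi|^2$, by the transpose of \eqref{symbol}. By Plancherel's theorem the integral in (a) equals the one in \eqref{monotone}. This proves (a).

Since $\pi$ is the projection onto a convex set, $|\delta_h\Sigma|^2\le j\,\delta_h\Sigma\cdot\delta_hb$ pointwise. Testing \eqref{EL} with $\delta_{-h}\delta_hw$, we find
\[
\|\delta_h\Sigma\|_2^2\le j\int\delta_h\Sigma\cdot\delta_hb\,dx=j\int\delta_h(v-w)\cdot\delta_hw\,dx\le j\|\delta_hv\|_2^2 .
\]
Therefore $\Sigma\in W^{1,2}$ and $\|De\|_2\le j^{-1}\|D\Sigma\|_2\le j^{-1/2}\|Dv\|_2$. We also have $j\|e\|_2^2\le2\mathcal M(v)\le\|v\|_2^2$, and (c) follows.

On the set $[|b|\le\lambda]$ the Sobolev function $\Sigma$ vanishes. Hence $D\Sigma=0$ a.e.\ on this set, and by \eqref{EL} also $v-w=0$ a.e.\ there. Since $v-w$ is a Sobolev function too, $D(v-w)=0$ a.e.\ on the same set. This is (b).
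\end{proof}

\section{Energy Estimates on Level Sets}

The next estimate assumes no pointwise relation between the gradient and the flux.

\begin{proposition}\label{energy}
Let $\D$ satisfy \eqref{symbol}, and let $\lambda>0$.
\begin{enumerate}
\item[(a)] If $v,\D v,G\in L^2(\R^n)$ and $\D^*G=0$, then
\[
\int_{\R^n}\Psi_\lambda(\D v,G)\,dx\le0 .
\]
\item[(b)] Let $v\in C^0([0,T];L^2(\R^n))$ with $v(0)=0$. If $\D v,G\in L^2(\R^n\times(0,T))$ and $v_t+\D^*G=0$, then
\[
\int_0^T\!\!\int_{\R^n}\Psi_\lambda(\D v,G)\,dxdt\le0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Mollification in $x$ preserves the hypotheses, and the integrals of $\Psi_\lambda$ are continuous under $L^2$ convergence. We may thus assume $v,G\in W^{1,2}(\R^n)$ in (a). In (b) we may assume $v,G\in L^2(0,T;W^{1,2}(\R^n))$ and $v_t\in L^2(\R^n\times(0,T))$.

We first work at a fixed time, with $w,a,b,e$ as in Lemma~\ref{trunc}. Almost everywhere,
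\[
\Psi_\lambda(a,G)\le(G-b)\cdot(a-b)+2Xe .
\]
On $[|b|>\lambda]$ this is Lemma~\ref{algebra}(b). On $[|b|\le\lambda]$ we have $a=b$, so the right-hand side vanishes, and Lemma~\ref{algebra}(a) applies. Integrating, and using Lemma~\ref{trunc}(a) and (c), we obtain
\begin{equation}\label{slice}
\int\Psi_\lambda(a,G)\,dx\le\int\D^*G\cdot(v-w)\,dx+2j^{-1/2}\|X\|_2\|v\|_{W^{1,2}} .
\end{equation}

In case (a) the first term on the right is zero. In case (b) it equals
\[
-\int v_t\cdot(v-\mathcal Tv)\,dx=-\frac d{dt}\mathcal M(v(t)),
\]
and its integral over $(0,T)$ is $-\mathcal M(v(T))\le0$. In both cases we conclude by letting $j\to\infty$.
\end{proof}

The following lemma takes the place of Gehring's lemma.

\begin{lemma}\label{gehring}
Let $a,G$ be square integrable on $\R^n$ or on $\R^n\times(0,T)$. Suppose that $\int\Psi_\lambda(a,G)\le0$ for all $\lambda>0$, and that
\[
Y\le kX+h
\]
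for some $k\in[0,1)$ and some function $h\ge0$. Put $p=1+1/k\in(2,\infty]$.
\begin{enumerate}
\item[(a)] If $2<q<p$ and $h\in L^q$, then $\|S\|_q\le c(k,q)\|h\|_q$.
\item[(b)] If $k>0$ and $h\in L^2\cap L^r$ for some $r>p$, then $S$ belongs to weak-$L^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Phi(\lambda)=\int(S-\lambda)_+^2$ is bounded and of class $C^1$ on $(0,\infty)$, with $\Phi'(\lambda)=-2\int(S-\lambda)_+$. The assumption on $Y$ gives
\[
(1+k)(X-Y-\lambda)\ge(1-k)(S-\lambda)-2k\lambda-2h .
\]
Multiplying by $(S-\lambda)_+$ and integrating, we get
\begin{equation}\label{ode}
(1-k)\Phi+k\lambda\Phi'\le2\int h\,(S-\lambda)_+ .
\end{equation}

(a) Choose $\delta>0$ such that $\beta:=1-k(q-1)-\delta q>0$. Distinguishing the cases $h\le\delta S$ and $h>\delta S$, we see that
\[
h(S-\lambda)_+\le\delta S(S-\lambda)_++\delta^{-1}h^2\chi_{[h>\delta\lambda]} .
\]
Since $\int S(S-\lambda)_+=\Phi-\frac12\lambda\Phi'$, inequality \eqref{ode} implies
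\[
(1-k-2\delta)\Phi+(k+\delta)\lambda\Phi'\le\frac2\delta\int_{[h>\delta\lambda]}h^2 .
\]
We multiply by $\lambda^{q-3}$ and integrate over $(0,\Lambda)$. We integrate the second term by parts and discard the non-negative boundary term. This yields
\[
\beta\int_0^\Lambda\lambda^{q-3}\Phi\,d\lambda\le\frac{2\delta^{1-q}}{q-2}\int h^q .
\]
As $\Lambda\to\infty$, the integral on the left tends to $\frac2{q(q-1)(q-2)}\int S^q$.

(b) The left-hand side of \eqref{ode} equals $k\lambda^{3-p}(\lambda^{p-2}\Phi)'$. Integrating from $0$, we find
\[
\lambda^p\,\big|[S>2\lambda]\big|\le\lambda^{p-2}\Phi(\lambda)\le c\int hS^{p-1}.
\]
By (a), $S\in L^q$ for $2\le q<p$. The last integral is therefore finite by H\"older's inequality, with an exponent for $h$ slightly larger than $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
In (i) take $a=Dv$ and $G=Dv+F$. In (ii) take $a=d\omega$. Proposition~\ref{energy} applies, and we have to show that $\|X\|_q\le(q-1)\|Y\|_q$.

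We may assume $Y\in L^q$. Lemma~\ref{gehring}(a), with $k=0$ and $h=Y$, gives $S\in L^q$. Since $|\Psi_\lambda|\le2S^2\chi_{[S>\lambda]}$, Fubini's theorem is applicable. By Lemma~\ref{algebra}(c),
\[
c_q\int\big(X^q-(q-1)^qY^q\big)\le\int_0^\infty\lambda^{q-3}\Big(\int\Psi_\lambda\Big)d\lambda\le0 .
\]

For (iii), let $\varphi=\varphi_1+i\varphi_2\in C^\infty_o(\mathbb C)$. Take $a=D\varphi_1$ and $G=(\partial_2\varphi_2,-\partial_1\varphi_2)$. Then $\dv G=0$, $X=|\varphi_z|$ and $Y=|\varphi_{\bar z}|$, so that (ii) gives
\[
\|\varphi_z\|_q\le(q-1)\|\varphi_{\bar z}\|_q .
\]
The functions $\varphi_{\bar z}$ are dense in $L^q$, so the norm is at most $q-1$. It is at least $q-1$ by \cite{Leh}. The kernel of the transform is symmetric, and the conjugate exponent follows by duality.
\end{proof}

\section{Estimate for the Solution}

In this section $0<m<1$. For $z=(x_o,t_o)$ we let
\[
Q_r(z)=B_r(x_o)\times\big(t_o-r^{1+\frac1m},\,t_o+r^{1+\frac1m}\big),\qquad Q_r=Q_r(0,0).
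\]
These cylinders are the balls of the metric $\max\{|x-y|,|t-s|^{m/(m+1)}\}$. We denote by $u_{z,r}$ the function \eqref{scaling} with $R=r$ and $M=r^{1/m}$. This scaling maps $Q_r(z)$ to $Q_1$, leaves the values of $Du^m$ unchanged, and multiplies $f$ by $r$.

We need two known results. The first is due to Chen \& DiBenedetto \cite{CD}; see also \cite[Chapter~IV]{DiB}. The second is the forward, backward and elliptic Harnack inequality of DiBenedetto, Gianazza \& Vespri \cite[Chapter~6]{DGV}, stated for one fixed radius.

\begin{proposition}\label{known}
Let $u$ be a local, weak solution to \eqref{eq}--\eqref{structure} in $Q_1$.
\begin{enumerate}
\item[(a)] If $0\le u\le M$ and $|f|\le1$, then $u$ is H\"older continuous on each compact subset of $Q_1$. The exponent and the constant depend only on the data, on $M$, and on the subset.
\item[(b)] Let $m>\frac{n-2}n$, $0\le u\le1$ and $f=0$. There are $\rho_o,\delta_o,c_o>0$, depending only on the data, such that for every $(x_o,t_o)\in Q_{1/2}$
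\[
u(x,t)\ge c_o\,u(x_o,t_o)\quad\text{if }\ |x-x_o|<\rho_o\ \text{ and }\ |t-t_o|<\delta_o\,u(x_o,t_o)^{1-m}.
\]
\end{enumerate}
\end{proposition}

We also use the standard chain rule, obtained by mollification in time as in \cite{AL}. Suppose that $u\ge0$ is bounded, that $Du^m,G,f\in L^2_\loc$, and that $u_t=\dv G+f$. Then for every test function $\phi$
\begin{equation}\label{chain}
\iint G\cdot Du^m\,\phi\,dxdt=\iint\Big[\frac{u^{m+1}}{m+1}\phi_t-u^mG\cdot D\phi+fu^m\phi\Big]dxdt .
\end{equation}

\begin{lemma}\label{decay}
Let $\frac{n-2}n<m<1$. There exist $\kappa,\eta\in(0,\frac12)$, depending only on the data, with the following property. If $u$ is a solution in $Q_1$ with $0\le u\le1$, $|f|\le\eta$ and $u^m(0,0)\le\eta$, then $u^m\le\kappa$ in $Q_\kappa$.
\end{lemma}

\begin{proof}
Take $\rho_o,\delta_o$ from Proposition~\ref{known}(b), for the ellipticity constants $\nu$ and $L^2/\nu$. Fix $\kappa<\min\{\rho_o,\frac12\}$ so small that
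\[
\delta_o^{-\frac m{1-m}}\kappa^{\frac{1+m}{1-m}}\le\frac\kappa2 .
\]
Suppose that no $\eta$ works. Then the conclusion fails for a sequence of solutions $u_i$, with fluxes $G_i=\A_i(x,t,u_i,Du_i^m)$, such that $\|f_i\|_\infty\to0$ and $u_i(0,0)\to0$.

By \eqref{chain} and \eqref{structure}, $Du_i^m$ and $G_i$ are bounded in $L^2_\loc$. By Proposition~\ref{known}(a), along a subsequence $u_i\to u$ locally uniformly, while $Du_i^m\to Du^m$ and $G_i\to G$ weakly in $L^2_\loc$. Thus $u_t=\dv G$ and $u(0,0)=0$.

Comparing \eqref{chain} for $u_i$ and for $u$, we see that $G_i\cdot Du_i^m\to G\cdot Du^m$ in the sense of distributions. Weak lower semicontinuity then gives
\[
G\cdot Du^m\ge\nu|Du^m|^2,\qquad G\cdot Du^m\ge\nu L^{-2}|G|^2\qquad\text{a.e.}
\]
In particular $|G|\le L^2\nu^{-1}|Du^m|$. By \eqref{matrix}, $u$ solves a homogeneous equation of the form \eqref{eq} with constants $\nu$ and $L^2/\nu$.

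Let $(x_o,t_o)\in Q_\kappa$. Since $u(0,0)=0$, Proposition~\ref{known}(b) forces $\delta_ou(x_o,t_o)^{1-m}\le|t_o|$. By the choice of $\kappa$, it follows that $u^m\le\kappa/2$ in $Q_\kappa$. Hence $u_i^m\le\kappa$ in $Q_\kappa$ for large $i$, a contradiction.
\end{proof}

\begin{proposition}\label{growth}
Let $\frac{n-2}n<m<1$, and let $u$ be a solution in $Q_2$ with $0\le u\le1$ and $|f|\le\eta$. If $z\in Q_1$ and $r:=u^m(z)>0$, then $u^m\le r/\eta$ in $Q_r(z)$.
\end{proposition}

\begin{proof}
Let $j\ge0$ be the first integer with $r>\eta\kappa^j$. We claim that $u^m\le\kappa^i$ in $Q_{\kappa^i}(z)$ for $0\le i\le j$. This is clear for $i=0$. If it holds for some $i<j$, then Lemma~\ref{decay} applies to $u_{z,\kappa^i}$ and gives the claim for $i+1$. In particular $r\le\kappa^j$, and so $u^m\le\kappa^j<r/\eta$ in $Q_r(z)$.
\end{proof}

\section{Higher Integrability}

\subsection{The Non-Degenerate Regime}
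We now localize the estimates of Section~4. In view of \eqref{distortion}, Theorem~\ref{systems} is the case $\mu=L$, $k=k_o$ of the next result.

\begin{proposition}\label{uniform}
Let $Q$ be a bounded, open cylinder. Let $u\in L^2(Q;\R^N)$, with $Du\in L^2_\loc(Q)$, satisfy $u_t=\dv G+f$, where $f\in L^\infty(Q)$. Assume that for some $\mu>0$ and $k\in[0,1)$
\[
|G-\mu Du|\le k|G+\mu Du|\qquad\text{a.e.\ in }Q .
\]
Then, for $Q'\Subset Q$ and $2\le q<1+1/k$,
\[
\|Du\|_{L^q(Q')}\le c\big(\|u\|_{L^2(Q)}+\|f\|_{L^\infty(Q)}\big),
\]
with $c=c(n,N,k,\mu,q,Q,Q')$. If $k>0$, then $Du$ belongs to weak-$L^{1+1/k}(Q')$.
\end{proposition}

\begin{proof}
After a rescaling of time we have $\mu=1$. The hypothesis implies $|G|\le\frac{1+k}{1-k}|Du|$ and $G\cdot Du\ge\frac{1-k}{1+k}|Du|^2$. Hence the case $q=2$ is the usual Caccioppoli inequality.

Suppose that $u,Du\in L^s_\loc(Q)$ for some $s\ge2$, and let $\bar s\in(s,\infty)$ satisfy $\frac1{\bar s}\ge\frac1s-\frac1{n+3}$. Take $0\le\zeta\in C^\infty_o(Q)$, and let $(t_1,t_2)$ be the time interval of $Q$. In $\R^n\times(t_1,t_2)$ we have
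\[
(\zeta u)_t=\dv(\zeta G)+g,\qquad g=\zeta f+u\zeta_t-G\,D\zeta\in L^2\cap L^s .
\]

The heat kernel $\Gamma$ and its gradient belong to $L^p(\R^n\times(0,t_2-t_1))$ for $1\le p<\frac{n+2}{n+1}$. By Young's inequality, space-time convolution with either of them maps $L^2\cap L^s$ into $L^2\cap L^{\bar s}$. Now
\[
\zeta u=\Gamma*g+D\Gamma*\big(\zeta G-D(\zeta u)\big),
\]
and $\zeta$ is arbitrary. Therefore $u\in L^{\bar s}_\loc(Q)$.

Put $\psi=\Gamma*g$ and $v=\zeta u-\psi$. Then $v(t_1)=0$ and $v_t=\dv\tilde G$, where
\[
\tilde G=\zeta G-D\psi,\qquad Dv=\zeta Du+u\otimes D\zeta-D\psi .
\]
By the triangle inequality, the pair $(Dv,\tilde G)$ satisfies $Y\le kX+h$ and $\zeta|Du|\le S+h$, with
\[
h=|u||D\zeta|+|D\psi|\in L^2\cap L^{\bar s}.
\]
Proposition~\ref{energy}(b) allows us to apply Lemma~\ref{gehring}. If $\bar s<1+1/k$, we get $\zeta Du\in L^{\bar s}$, with an estimate. If $\bar s>1+1/k$, we get that $\zeta Du$ is in weak-$L^{1+1/k}$. Starting from $s=2$, finitely many steps prove both assertions.
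\end{proof}

\begin{remark}
Let $G=\mathbb M(x,t)Du$, where $\mathbb M$ is symmetric with eigenvalues in $[\nu,L]$. Then we can take $\mu=\sqrt{\nu L}$ and $k=\frac{\sqrt L-\sqrt\nu}{\sqrt L+\sqrt\nu}$. The threshold becomes $\frac{2\sqrt L}{\sqrt L-\sqrt\nu}$, which is exactly the exponent of Meyers' example \cite{Mey}.
\end{remark}

\begin{lemma}\label{nondeg}
Let $0<m<1$ and $2\le q<q_o$. There is $\delta\in(0,\frac12)$, depending only on the data and on $q$, with the following property. If $u$ is a solution in $Q_\rho$ with $|u-1|\le\delta$ and $|f|\le1$, then
\[
\|Du^m\|_{L^q(Q_{\rho/2})}\le c(n,m,\nu,L,q,\rho).
\]
\end{lemma}

\begin{proof}
We have $Du^m=mu^{m-1}Du$. Hence the flux satisfies $G\cdot Du\ge\nu'|Du|^2$ and $|G|\le L'|Du|$, where
\[
\nu'=m\nu(1+\delta)^{m-1},\qquad L'=mL(1-\delta)^{m-1}.
\]
For small $\delta$ we still have $q<q_o(\nu',L')$. The claim follows from \eqref{distortion} and Proposition~\ref{uniform}.
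\end{proof}

\subsection{Covering}
\begin{thm}[Intrinsic]\label{intrinsic}
Let $\frac{n-2}n<m<1$ and $2\le q<q_o$, and let $\eta$ be as in Lemma~\ref{decay}. For $M,R>0$ put $\theta=M^{1-m}$. Suppose that $u$ is a solution with $0\le u\le M$ and $R^2|f|\le\eta M^m$ in
\[
B_{2R}(x_o)\times\big(t_o-2^{1+\frac1m}\theta R^2,\ t_o+2^{1+\frac1m}\theta R^2\big).
\]
Then, with a constant $c$ depending only on the data and on $q$,
\[
\frac1{\theta R^{n+2}}\int_{t_o-\theta R^2}^{t_o+\theta R^2}\int_{B_R(x_o)}|Du^m|^q\,dxdt\le c\Big(\frac{M^m}R\Big)^q .
\]
\end{thm}

\begin{proof}
By \eqref{scaling} we may assume $M=R=1$ and $(x_o,t_o)=(0,0)$. Let $z\in Q_1\cap[u>0]$ and $r=u^m(z)$. By Proposition~\ref{growth}, the solution $u_{z,r}$ is bounded by $\eta^{-1/m}$ in $Q_1$, and it equals $1$ at the origin.

Proposition~\ref{known}(a) provides $\rho\in(0,\frac12)$, depending only on the data and on $q$, such that $|u_{z,r}-1|\le\delta$ in $Q_\rho$. We apply Lemma~\ref{nondeg} and scale back. With $r_z=\rho r/10$, this gives
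\[
\iint_{Q_{5r_z}(z)}|Du^m|^q\,dxdt\le c\,|Q_{r_z}(z)| .
\]

By Vitali's covering lemma there are countably many pairwise disjoint cylinders $Q_{r_{z_i}}(z_i)\subset Q_2$ such that the cylinders $Q_{5r_{z_i}}(z_i)$ cover $Q_1\cap[u>0]$. Since $Du^m=0$ a.e.\ on $[u=0]$, we conclude that
\[
\iint_{Q_1}|Du^m|^q\,dxdt\le c\sum_i|Q_{r_{z_i}}(z_i)|\le c\,|Q_2| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $m=1$, parts (i) and (ii) are contained in Theorem~\ref{systems}. Let $m<1$. Part (i) follows from Theorem~\ref{intrinsic}, with $M$ a local bound for $u$ and $R$ small. For (ii), let $u(x_o,t_o)>0$, and use \eqref{scaling} with $M=u(x_o,t_o)$. By continuity, Lemma~\ref{nondeg} applies to $\tilde u$ when $R$ is small.

It remains to prove optimality. Let $K=\frac{1+k_o}{1-k_o}$, so that
\[
\frac{2K}{K-1}=q_o,\qquad\frac{2K}{1+K^2}=\frac\nu L .
\]
By \cite{AFS}, on the unit disc of $\R^2$ there are a measurable function $\gamma$ with values in $\{1/K,K\}$ and a $W^{1,2}$ solution of $\dv(\gamma Dh)=0$ such that $\int_B|Dh|^{2K/(K-1)}dx=\infty$ for every smaller disc $B$.

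Identify $\R^2$ with $\mathbb C$. The field $i\gamma Dh$ is curl free, so there is a function $v$ with $Dv=(1+i\gamma)Dh$. The field
\[
L(\gamma+i)Dh=L\,\frac{\gamma+i}{1+i\gamma}\,Dv=:\mathbb M(x)Dv
\]
is divergence free. The complex number $\mathbb M$ has modulus $L$ and real part $\frac{2L\gamma}{1+\gamma^2}=\nu$. Hence $\A=\mathbb M(x)\xi$ satisfies \eqref{structure}.

By De Giorgi's theorem $v$ is bounded on $B_{1/2}$, and after adding a constant we have $v\ge1$ there. Then $u=v^{1/m}$ is a stationary solution, and $|Du^m|\ge|Dh|\notin L^{q_o}_\loc$. For $n\ge3$ we let $u$ be independent of $x_3,\dots,x_n$, and we let $\A$ act as multiplication by $L$ in these directions.
\end{proof}

\section{Quasiregular Mappings}

In this section we prove Theorem~\ref{qr}. The map $\varphi$ is continuous by Reshetnyak's theorem \cite{Res}. Take $0\le\zeta\in C^\infty_o(E)$ and set $v=\zeta\varphi\in W^{1,n}(\R^n;\R^n)$.

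The matrix $\zeta D\varphi$ satisfies the distortion inequality, and $Dv-\zeta D\varphi$ is bounded. Hence, given $K'>K$, there is $\lambda_o>0$ such that
\begin{equation}\label{cone}
\|Dv\|^n\le K'\det Dv\qquad\text{a.e.\ on }[\|Dv\|\ge\lambda_o].
\end{equation}
It suffices to show that $Dv\in L^q$ for $n<q<\frac{nK'}{K'-1}$.

\subsection{Even Dimensions}
Let $n=2l$. Following \cite{IM}, we put
\[
a=d\big(v^1dv^2\wedge\dots\wedge dv^l\big),\qquad G=*^{-1}\big(dv^{l+1}\wedge\dots\wedge dv^n\big).
\]
These forms and the displayed primitive of $a$ are in $L^2$, and $d^*G=0$. Thus Proposition~\ref{energy}(a) applies.

Consider a point where $\|Dv\|\ge\lambda_o$, and let $\sigma_1,\dots,\sigma_n$ be the singular values of $Dv$. For a set $I$ of $l$ indices write $\sigma_I=\prod_{i\in I}\sigma_i$. Rotations commute with the Hodge star. Hence, by the singular value decomposition, in a suitable orthonormal basis $(e_I)$ of $l$-forms
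\[
a=\sum_I\sigma_I\,\omega_Ie_I,\qquad G=\sum_I\sigma_{I^c}\,\omega_Ie_I,\qquad\sum_I\omega_I^2=1 .
\]
By \eqref{cone}, $\sigma_I/\sigma_{I^c}=\sigma_I^2/\det Dv\le K'$ for every $I$. Therefore
\[
Y\le\frac{K'-1}{K'+1}\,X,\qquad S^2\ge a\cdot G=\det Dv\ge\frac{\|Dv\|^{2l}}{K'} .
\]
On the remaining set $Y$ is bounded and compactly supported, and we take its restriction to that set as $h$. Lemma~\ref{gehring}(a) gives $\|Dv\|^l\in L^p$ for $2<p<\frac{2K'}{K'-1}$, which is the claim.

\subsection{Dimension Three}
For $3\times3$ matrices define
\begin{align*}
\NN(A,B)&=2(\det A-\det B)-(\cof B+B)\cdot(A-B)\\
&=2\det A+\det B+|B|^2-(\cof B+B)\cdot A,\\
g(A)&=(\|A\|-1)_+\Big(\frac{\det A}{\|A\|^2}\,(\|A\|+1)-2\Big),\qquad g(0)=0 .
\end{align*}
These replace $(G-b)\cdot(a-b)$ and $\Psi_1$.

\begin{lemma}\label{cubic}
Suppose that $\det A\ge0$ or $|A|\le\frac12$.
\begin{enumerate}
\item[(a)] If $|A|^2\le3$, then $g(A)\le0$.
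\item[(b)] If $|B|^2=3$, then $2g(A)\le\NN(A,B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A matrix with $|A|^2\le3$ has $|\det A|\le1$, and this gives (a).

For (b), put $C=\cof B+B$, and note that $|\det B|\le1$ and $|C|\le2\sqrt3$. If $|A|\le\frac12$, then $g(A)=0$ and $\NN\ge2-\frac14-\sqrt3>0$. From now on let $\det A\ge0$.

\emph{Step 1: $\NN\ge0$ when $\|A\|\le1$.} The function $\NN$ does not change if both arguments are multiplied by the same rotations on the left and on the right. We may thus take $A$ diagonal, with entries in $[0,1]$. As $\NN$ is affine in each of these entries, we may assume that they equal $0$ or $1$.

If $A=I$, expanding the determinant and using $|B|^2=3$ gives
\[
\NN=|B-I|^2+\det(B-I).
\]
This is non-negative, because $|\det(B-I)|\le3^{-3/2}|B-I|^3$ and $|B-I|\le2\sqrt3$.

If $A$ has rank $r\le2$, then $\NN=3+\det B-C\cdot A$, and $C\cdot A$ is at most the sum of the $r$ largest singular values of $C$. Write $B=R\diag(b_1,b_2,b_3)R'$ with rotations $R,R'$ and real $b_i$. The singular values of $C$ are the numbers $|c_i|$, where $c_i=b_i+b_jb_k$ and $\{i,j,k\}=\{1,2,3\}$.

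Changing the signs of two of the $b_i$ changes the signs of the corresponding two $c_i$. It leaves the third one and $\det B$ unchanged. The case $r=0$ being trivial, it is therefore enough to prove that
\[
F_1:=3+b_1b_2b_3-c_1\ge0,\qquad F_2:=3+b_1b_2b_3-c_1-c_2\ge0
\]
whenever $b_1^2+b_2^2+b_3^2=3$.

We have $F_1=2+(1-b_1)(1-b_2b_3)$. The product can be negative only if $b_1>1$, in which case $|b_2b_3|\le1$, or if $1<b_2b_3\le\frac32$, in which case $|b_1|\le1$. In both cases it is at least $-2$.

For $F_2$ put $s=b_1+b_2$ and $d=b_3$. If $|d|\le1$, then
\[
F_2=\frac12\sum_i(b_i-1)^2+d\,(b_1-1)(b_2-1)\ge0 .
\]
If $d>1$, then
\[
2dF_2=(ds-1-d)^2+(d-1)^2(d^2+2d-1)\ge0 .
\]
If $d<-1$, then $|s|\le2$ and $|1+d|\le1$, so that $F_2\ge2-|s||1+d|\ge0$.

\emph{Step 2: $\sigma:=\|A\|>1$.} By Step~1 and $\det B\le1$,
\[
\NN(A,B)=\sigma\,\NN(A/\sigma,B)+2(1-\sigma^{-2})\det A-(\sigma-1)(3+\det B)\ge2g(A).\qedhere
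\]
\end{proof}

Let $\lambda\ge\lambda_1:=2\sqrt3\,\lambda_o$ and $A=Dv/\lambda$. By \eqref{cone}, $A$ satisfies the hypothesis of Lemma~\ref{cubic} almost everywhere. We apply Lemma~\ref{trunc} to $v/\lambda$, with $\D=D$ and level $\sqrt3$, and we write $B=Dw$.

By the Sobolev embedding, the excess $e=(|B|-\sqrt3)_+$ tends to $0$ in $L^3(\R^3)$ as $j\to\infty$, and $w\in W^{1,3}(\R^3;\R^3)$. Consequently $\det A$, $\det B$ and $\cof B\cdot(A-B)$ all have zero integral. By Lemma~\ref{trunc}(a),
\[
\int\NN(A,B)\,dx=-\int B\cdot(A-B)\,dx\le0 .
\]

On $[e=0]$ we have $A=B$ a.e., so that $2g(A)\le0=\NN(A,B)$ by Lemma~\ref{cubic}(a). On $[e>0]$ we use Lemma~\ref{cubic}(b) for the matrix $\sqrt3B/|B|$, which lies at distance $e$ from $B$. This gives
\[
2g(A)\le\NN(A,B)+c\,e\,(1+e+|A|)^2 .
\]
The set $[e>0]$ has measure at most $\|A\|_2^2/3$. By H\"older's inequality, the integral of the last term tends to $0$ as $j\to\infty$. Therefore $\int g(Dv/\lambda)\,dx\le0$. With $\sigma=\|Dv\|$ and $\alpha=1/K'$, this and \eqref{cone} yield
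\begin{equation}\label{level3}
\int_{\R^3}(\sigma-\lambda)_+\big(\alpha\sigma(\sigma+\lambda)-2\lambda^2\big)\,dx\le0\qquad\text{for all }\lambda\ge\lambda_1 .
\end{equation}

Fix $3<q<\frac3{1-\alpha}=\frac{3K'}{K'-1}$, and define
\[
\Theta(t)=\int_0^{\min\{t,1\}}(1-y)\big(\alpha(1+y)-2y^2\big)y^{q-4}\,dy .
\]
The integrand is first positive and then negative, and
\[
\Theta(1)=\frac2{(q-1)(q-3)}\Big(\alpha-\frac{q-3}q\Big)>0 .
\]
Hence $0\le\Theta(t)\le c\,t^{q-3}$ for all $t\ge0$. Multiplying \eqref{level3} by $\lambda^{q-4}$ and integrating over $(\lambda_1,\Lambda)$, we obtain
\[
\Theta(1)\int_{[\sigma\le\Lambda]}\sigma^q\,dx\le\int\sigma^q\,\Theta\Big(\frac\Lambda\sigma\Big)dx\le\int\sigma^q\,\Theta\Big(\frac{\lambda_1}\sigma\Big)dx\le c\,\lambda_1^{q-3}\int\sigma^3dx .
\]
Letting $\Lambda\to\infty$ shows that $Dv\in L^q$. This completes the proof of Theorem~\ref{qr}.\qed

\end{document}
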